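\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\def\bb#1{\mathbb{#1}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[The exotic 8-sphere and wild automorphisms]{Complexifying the exotic 8-sphere and wild automorphisms of an affine quadric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Here we turn a clutching diffeomorphism of the exotic 8-sphere into an explicit polynomial automorphism of the 7-dimensional complex affine quadric. It is wild in a strong sense: it is neither a product nor a limit of products of linear automorphisms and elements of connected groups of automorphisms. As an application we obtain a polynomial involution of this quadric which cannot be linearized.
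\end{abstract}

\maketitle

\section{Introduction}

A polynomial automorphism of an affine space, or of the affine quadric
\[Q_n=\{z\in\bb C^{n+1}~|~z_0^2+\dots+z_n^2=1\},\]
is called \emph{wild} if it is not a composition of linear and elementary automorphisms. There are none in dimension two (see \cite{GD} for $Q_2$). Shestakov and Umirbaev \cite{SU} proved that Nagata's automorphism of $\bb C^3$ is wild, and Lamy and V\'en\'ereau \cite{LV} adapted their theory to find wild automorphisms of $Q_3$.

Both proofs rest on degree estimates which are special to dimension three. Moreover, in both cases the wild automorphism still belongs to an algebraic action of the additive group. This leaves two questions about the generators of $\mathrm{Aut}(Q_n)$:
\begin{enumerate}
\item Does some quadric of dimension greater than three have a wild automorphism?
\item Is $\mathrm{Aut}(Q_n)$ always generated by $O_{n+1}(\bb C)$ together with the connected algebraic groups acting on $Q_n$?
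\end{enumerate}
The second is the analogue for quadrics of the exponential generators conjecture for affine space (see \cite{Es}). To our knowledge, both have remained open. Elementary automorphisms lie in connected algebraic groups, so a counterexample to (2) is also wild.

Our starting point comes from differential topology. Let a group $K$ act on a manifold $X$ and let $t:X\to K$ satisfy either $t(kx)=kt(x)k^{-1}$ or $t(kx)=t(x)$. Then
\begin{equation}\label{eq reentrance}
\hat t(x)=t(x)x
\end{equation}
is invertible, with inverse $x\mapsto t(x)^{-1}x$. This is the \emph{reentrance} of Dur\'an and Rigas \cite{DR}. Speran\c ca \cite{Sp} pulled back the Gromoll-Meyer construction along a map built from the suspended Hopf map
\begin{equation}\label{eq eta}
(\lambda,x)\longmapsto\frac{\lambda+xi\bar x}{\sqrt{\lambda^2+|x|^4}},\qquad (\lambda,x)\in S^4\subset\bb R\times\bb H,
\end{equation}
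and recognized the exotic 8-sphere through the resulting reentrances. This circle of ideas has recently produced positively curved exotic spheres (see \cite{GG,LLY} and the references there).

We use another feature of \eqref{eq reentrance}: if $t$ is polynomial, so are $\hat t$ and its inverse. There is no nonconstant real polynomial map $S^4\to S^3$ \cite{Wo1}, but over $\bb C$ the square root in \eqref{eq eta} can be removed. Pulling the resulting map back to $Q_7$, we get an automorphism which answers question (1) affirmatively and question (2) negatively (Theorem \ref{thm main}). The obstruction survives even among holomorphic automorphisms. The construction is specific to $Q_7$, and we make no claim about the other quadrics or about affine space.

The wildness is detected by symplectic topology, through a theorem of Abouzaid \cite{Ab}. The idea of applying that theorem to reparametrizations of the zero section is due to Dimitroglou Rizell and Evans \cite{DE}. The passage from Stein to symplectic manifolds follows Eliashberg and Gromov \cite{EG}. For polynomial representatives of homotopy classes on complex quadrics see \cite{Wo2,AF}; we claim no novelty for the existence of the one we write down.

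In the last section we apply the theorem to the linearization problem. Finite groups of tame automorphisms of $Q_3$ are linearizable \cite{BFL}. On $Q_7$ we exhibit a polynomial involution which is not conjugate to a linear one, even holomorphically.

\section{Pulling Back a Polynomial Map to the 7 dimensional Quadric}

We realize the quaternions as $\bb H=\bb R\cdot SU(2)\subset M_2(\bb C)$, so that $\bb H\otimes\bb C=M_2(\bb C)$. The squared norm extends to the determinant and the conjugation extends to the adjugate, which we denote by $A\mapsto\bar A$. Thus $A\bar A=\det A$, and a bar never denotes complex conjugation. The complexifications of $S^7\subset\bb H^2$ and $S^4\subset\bb R\times\bb H$ are
\begin{align*}
Q_7&=\{(A,B)\in M_2(\bb C)^2~|~\det A+\det B=1\},\\
Q_4&=\{(\lambda,Z)\in\bb C\times M_2(\bb C)~|~\lambda^2+\det Z=1\}.
\end{align*}
The group $G=SL_2(\bb C)$ acts on $Q_7$ by $g(A,B)=(gA,gB)$, and the Hopf map
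\[\pi:Q_7\to Q_4,\qquad \pi(A,B)=(\det A-\det B,\ 2\bar AB)\]
is invariant. Over $\lambda\neq-1$, a point of the fiber is given by an arbitrary $A$ with $\det A=(1+\lambda)/2$, together with $B=AZ/(1+\lambda)$. A symmetric description holds over $\lambda\neq1$. Hence $\pi$ is a holomorphic submersion whose fibers are the orbits.

Any smooth map $\gamma:Q_4\to G$ can be pulled back by $\pi$ to an invariant map on $Q_7$. We denote its reentrance by
\[\Phi_\gamma(x)=\gamma(\pi(x))\,x.\]
We have $\Phi_\gamma\Phi_{\gamma'}=\Phi_{\gamma\gamma'}$, so $\Phi_\gamma$ is a diffeomorphism. It maps each fiber of $\pi$ biholomorphically to itself, and it is a polynomial automorphism when $\gamma$ is polynomial.

\subsection{The automorphism}
For $\mu\in\bb C$ put
\[C_\mu=\begin{pmatrix}0&1\\-1&\mu\end{pmatrix}.\]
Since $\det C_\mu=1$ and $\tr(\bar ZC_\mu Z)=\mu\det Z$, we get
\begin{equation}\label{eq det}
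\det(\lambda+\bar ZC_\mu Z)=\lambda^2+\lambda\mu\det Z+(\det Z)^2.
\end{equation}
For $\mu=\lambda$ the right side is $\lambda^2+\det Z\,(\lambda^2+\det Z)$, which equals $1$ on $Q_4$. We therefore have a polynomial map
\begin{equation}\label{eq theta}
\theta:Q_4\to G,\qquad\theta(\lambda,Z)=\lambda+\bar ZC_\lambda Z.
\end{equation}

The quadric $Q_4$ deformation retracts to $S^4$ and $G$ deformation retracts to $S^3$. So the homotopy classes of maps $Q_4\to G$ form the group $\pi_4(S^3)=\bb Z_2$, and we claim that $\theta$ is its generator. Indeed, on $S^4$ we have $\lambda\in\bb R$ and $\det Z=|Z|^2$, so \eqref{eq det} is positive for $\mu=s\lambda$ and $0\le s\le1$. Dividing $\lambda+\bar ZC_{s\lambda}Z$ by the positive square root of its determinant gives a homotopy in $G$. Since $C_0$ is a unit imaginary quaternion, this homotopy ends at a suspension of the Hopf map, as in \eqref{eq eta}.

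Let $\Hol(Q_7)$ be the topological group of holomorphic automorphisms of $Q_7$, with the compact-open topology. Our main result concerns the polynomial automorphism
\[\Phi=\Phi_\theta,\qquad \Phi(A,B)=(\theta A,\theta B),\]
where $\theta$ is evaluated at $\pi(A,B)$.

\begin{theorem}\label{thm main}
There is an open subgroup of $\Hol(Q_7)$ which contains $O_8(\bb C)$ and does not contain $\Phi$. In particular, $\Phi$ is not a product of linear automorphisms and elements of connected groups acting continuously by holomorphic automorphisms, nor a locally uniform limit of such products. Hence $\Phi$ is wild.
\end{theorem}

The second sentence follows from the first, because an open subgroup is closed and contains every connected subgroup. The first is proved in section \ref{sec Lagrangian}.

\section{Recognizing an Exotic Diffeomorphism}

We now study the real counterpart of $\Phi$. For an orientation preserving diffeomorphism $\sigma$ of $S^7$, write $\Sigma_\sigma=D^8\cup_\sigma D^8$. Its diffeomorphism type depends only on the isotopy class of $\sigma$.

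The open set $\{(x,y)\in S^7~|~x\neq0\}$ has coordinates
\begin{equation}\label{eq chart}
(u,h)\longmapsto\big(h\sqrt{1-|u|^2},\ hu\big),\qquad u\in\bb H,\ |u|<1,\ h\in S^3.
\end{equation}
Here $u$ is a coordinate on $S^4$ minus a point, and $\pi$ is the projection to $u$. Choose a smooth nondecreasing function $\chi$ with $\chi=0$ near $0$ and $\chi=\pi$ on $[1/2,1]$, and set
\[\beta(u)=-\exp\Big(\chi(|u|)\frac{ui\bar u}{|u|^2}\Big).\]
This is $-1$ near $u=0$ and $1$ for $|u|\ge1/2$. It extends to a smooth map $\beta:S^4\to S^3$ which is, up to sign, a suspension of the Hopf map. So $\beta$ generates $\pi_4(S^3)$. Define diffeomorphisms of $S^7$, supported in $|u|\le1/2$, by
\[L(u,h)=(u,\beta(u)h),\qquad R(u,h)=(u,h\beta(u)).\]
Observe that $L(p)=\beta(\pi(p))\,p$ for all $p\in S^7$.

To identify $\Sigma_L$ we use the plumbing description of the exotic 8-sphere. Let $a:S^4\to SO(4)$ be an essential map $S^4\to S^3$ followed by the conjugation action of $S^3$ on $\bb H$. Let $c:S^3\to SO(5)$ be given by $c(h)(u,s)=(hu,s)$ on $\bb H\times\bb R$. Consider the diffeomorphisms of $S^4\times S^3$
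\[f_a(v,h)=(v,a(v)h),\qquad g_c(v,h)=(c(h)v,h).\]
In the next statement the gluing map goes from the boundary of the first piece to that of the second.

\begin{theorem}[\cite{Sp}, Theorem 1 and its proof; \cite{Fr,Sch}]\label{thm plumbing}
The manifold
\[D^5\times S^3\cup_{g_c^{-1}f_a}S^4\times D^4\]
is the exotic 8-sphere.
\end{theorem}

The same manifold results from each of the four gluing maps $g_c^{\pm1}f_a^{\pm1}$. In fact, $a^{-1}$ is homotopic to $a$. Also, the map $(v,h)\mapsto(v,\bar h)$ extends over both pieces, commutes with $f_a$ and conjugates $g_c$ to $g_c^{-1}$.

\begin{prop}\label{prop exotic}
$\Sigma_L$ is the exotic 8-sphere.
\end{prop}

The relation between twists along a Hopf fiber and plumbings also appears in \cite[Theorem C]{LLY}, in dimensions at least nine. What we need in addition is that $R$ does not contribute.

\begin{proof}
For $0\le s\le1$ define $t_s:S^7\to S^3$ by
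\[t_s(x,y)=-\exp\Big(s\chi(|y|)\frac{yi\bar y}{|y|^2}\Big).\]
These maps are smooth, as $\chi$ vanishes near $0$, and $t_s(qx,qy)=qt_s(x,y)q^{-1}$. So the reentrances $\hat t_s$ form an isotopy. In the coordinates \eqref{eq chart} we have $t_1=h\beta(u)h^{-1}$, and therefore $\hat t_1=R$. Since $\hat t_0=-\id$ lies in $SO(8)$, $R$ is isotopic to the identity. We may thus replace $L$ by
\[LR^{-1}(u,h)=(u,\beta(u)h\beta(u)^{-1}).\]

Regard $S^7$ as the equator $s=0$ of $S^8\subset\bb H^2\times\bb R$, and let $D^5\subset\bb H\times\bb R$ be the ball of radius $3/4$. Consider the embeddings of $D^5\times S^3$ in $S^8$
\[J_0((u,s),h)=\big(h\sqrt{1-|u|^2-s^2},\,u,\,s\big),\qquad J=J_0\circ g_c.\]
They have the same image. The closure of its complement is $S^4\times D^4$, attached by the identity with respect to $J_0$, and hence by $g_c$ with respect to $J$. On $s=0$ the embedding $J$ is the chart \eqref{eq chart}.

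We obtain $\Sigma_{LR^{-1}}$ by cutting $S^8$ along the equator and regluing. Let $D_+=D^5\cap\{s\ge0\}$. The support of $LR^{-1}$ lies over the interior of the flat face of $D_+$. So we get the same manifold by removing $J(D_+\times S^3)$ and gluing it back by $f_a^{\pm1}$, where $a$ is conjugation by $\beta$ on the flat face and the identity on the rest of $\partial D_+$. After rounding its corner, $D_+$ can be expanded to $D^5$ by an isotopy. The result is $D^5\times S^3\cup_{g_cf_a^{\pm1}}S^4\times D^4$, and Theorem \ref{thm plumbing} applies.
\end{proof}

\section{Lagrangian Spheres and Holomorphic Automorphisms}\label{sec Lagrangian}

Write the points of $Q_n$ as $z=x+iy$ with $x,y\in\bb R^{n+1}$, so that $|x|^2-|y|^2=1$ and $\langle x,y\rangle=0$. The function $\rho_n=|y|^2$ is proper and strictly plurisubharmonic on $Q_n$, and it attains its minimum exactly on $S^n$. The diffeomorphism
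\[Q_n\to T^*S^n,\qquad x+iy\mapsto(x/|x|,\ |x|y)\]
pulls the canonical 1-form back to $\langle y,dx\rangle$. Up to a constant factor, it therefore identifies $dd^c\rho_n$ with the canonical symplectic form, and it takes $S^n$ to the zero section. We write $\rho=\rho_7$ and $\omega=dd^c\rho$, and we denote the inclusion $S^7\to Q_7$ by $\iota$.

We first show that the parametrized spheres $\iota$ and $\iota\circ L$ are symplectically different. This relies on two known results.

\begin{theorem}[\cite{Ab}, Theorem 1.1]\label{thm Abouzaid}
A homotopy sphere which embeds as a Lagrangian submanifold of $T^*S^{4k+1}$ bounds a compact parallelizable manifold.
\end{theorem}

Let $S^1\times D^8\subset S^9$ be a tubular neighborhood of a circle, with the framing that represents the stable Hopf class $\eta$. Removing it and gluing it back by $\id\times\sigma$ gives a homotopy 9-sphere $\Sigma_\sigma\cdot\eta$. Recall from \cite{KM} the homomorphism $p:\Theta_n\to\operatorname{coker}J_n$, whose kernel consists of the spheres that bound parallelizable manifolds.

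\begin{theorem}[\cite{Br}]\label{thm Bredon}
$p(\Sigma_\sigma\cdot\eta)=p(\Sigma_\sigma)\,\eta$.
\end{theorem}

In Toda's notation \cite{To}, $p$ takes the exotic 8-sphere to the class of $\epsilon$. The stable 9-stem has $\bb Z_2$-basis $\nu^3,\mu,\eta\epsilon$, and the image of $J_9$ is generated by $\nu^3+\eta\epsilon$. By Proposition \ref{prop exotic} and Theorem \ref{thm Bredon}, $\Sigma_L\cdot\eta$ does not bound a parallelizable manifold.

\begin{prop}\label{prop Lagrangian}
There is no smooth path of Lagrangian embeddings $S^7\to(Q_7,\omega)$ from $\iota$ to $\iota\circ L$.
\end{prop}

\begin{proof}
We use the suspension argument of \cite{DE}. Suppose that $e_t:S^7\to T^*S^7$, $t\in\bb R$, is a smooth family of Lagrangian embeddings with $e_t=\iota$ for $t\le0$ and $e_t=\iota\circ L$ for $t\ge1$. The 1-form $\omega(\partial_te_t,de_t(\cdot))$ on $S^7$ is closed. It is therefore $dH_t$ for a unique function $H_t$ vanishing at a fixed base point, and $H_t=0$ for $t\notin(0,1)$. Give $T^*\bb R$ the form $d\xi\wedge dt$. Then
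\[S^7\times\bb R\to T^*S^7\times T^*\bb R,\qquad(x,t)\mapsto(e_t(x),t,H_t(x))\]
is a Lagrangian embedding, whose image agrees with the zero section for $t\notin(0,1)$.

Take its product with the zero section of $T^*S^1$. Identify $S^1\times S^7\times\bb R$ with a punctured tubular neighborhood of the $\eta$-framed circle in $S^9$, with $t$ as radial parameter. Over this open set, replace the zero section of $T^*S^9$ by the Lagrangian just constructed. We get a closed embedded Lagrangian in $T^*S^9$. It consists of the two components of $S^9\setminus\{0<t<1\}$, joined by a cylinder $S^1\times S^7\times[0,1]$ which is attached by the identity at one end and by $\id\times L$ at the other. So it is diffeomorphic to $\Sigma_L\cdot\eta$, contradicting Theorem \ref{thm Abouzaid}.
\end{proof}

Holomorphic automorphisms do not preserve $\omega$, so we let the K\"ahler form vary. A \emph{potential} for an embedding $e:S^7\to Q_7$ is a smooth strictly plurisubharmonic function $\phi$ on $Q_7$ whose differential vanishes at every point of $e(S^7)$. In that case $e^*d^c\phi=0$, so $e$ is Lagrangian for $dd^c\phi$. For example, $\rho$ is a potential for $\iota$.

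We write $e_0\sim e_1$ if there is a smooth path $e_t$ of embeddings with a smooth path $\phi_t$ of potentials. The potentials of a given embedding form a convex set, so $\sim$ is an equivalence relation on the embeddings which admit one. It is compatible with reparametrizations of $S^7$. The group $\Hol(Q_7)$ acts on the equivalence classes, through $(e,\phi)\mapsto(\Psi e,\phi\circ\Psi^{-1})$.

It is enough to construct potentials on a large compact set. Let $B_r=\{\rho\le r\}$.

\begin{lem}\label{lem cutoff}
Let $\phi_t$, $t\in[0,1]$, be a smooth family of functions on $Q_7$ which are strictly plurisubharmonic on $B_{r+1}$. Then there are a constant $C>0$ and a smooth family $\psi_t$ of strictly plurisubharmonic functions on $Q_7$ such that $\psi_t=\phi_t$ on $B_r$ and $\psi_t-C\rho$ is constant outside $B_{r+1}$.
\end{lem}

\begin{proof}
Choose a smooth function $\kappa$ with $\kappa=1$ on $(-\infty,r+\frac12]$ and $\kappa=0$ on $[r+1,\infty)$. Choose a smooth convex function $k$ with $k=0$ on $(-\infty,r]$, $k'>0$ on $(r,\infty)$ and $k'=1$ on $[r+1,\infty)$. Put
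\[\psi_t=\kappa(\rho)\phi_t+Ck(\rho).\]
The function $k(\rho)$ is plurisubharmonic, and strictly so where $\rho>r$. Hence $\psi_t$ is strictly plurisubharmonic on $B_{r+1/2}$ and outside $B_{r+1}$. On the remaining compact shell it is so for $C$ large, uniformly in $t$.
\end{proof}

\begin{lem}\label{lem Moser}
Let $\sigma$ be a diffeomorphism of $S^7$. If $\iota\sim\iota\circ\sigma$, then $\iota$ and $\iota\circ\sigma$ are joined by a smooth path of Lagrangian embeddings in $(Q_7,\omega)$.
\end{lem}

\begin{proof}
Let $(e_t,\phi_t)$ be a path as in the definition of $\sim$, and choose $r$ so that every $e_t(S^7)$ lies in the interior of $B_r$. Apply Lemma \ref{lem cutoff} and divide by $C$. We get potentials $\psi_t$ for $e_t$ such that $d(\psi_t-\rho)$ is supported in $B_{r+1}$. The function $\rho$ is a potential for both end embeddings. Prolonging the path at each end by a straight segment of potentials, and reparametrizing, we may assume $\psi_0=\psi_1=\rho$.

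For each $t$, the forms
\[\omega_{s,t}=dd^c\big((1-s)\rho+s\psi_t\big),\qquad 0\le s\le1,\]
are K\"ahler. The vector fields defined by $\omega_{s,t}(X_{s,t},\cdot)=-d^c(\psi_t-\rho)$ have compact support. Integrating in $s$, Moser's argument gives diffeomorphisms $F_t$, smooth in $t$, with $F_t^*dd^c\psi_t=\omega$ and $F_0=F_1=\id$. The required path is $F_t^{-1}\circ e_t$.
\end{proof}

\begin{lem}\label{lem open}
The subgroup $\Gamma=\{\Psi\in\Hol(Q_7)~|~\Psi\iota\sim\iota\}$ is open.
\end{lem}

\begin{proof}
It is a subgroup, being the stabilizer of the class of $\iota$. So it suffices to show that it contains a neighborhood of the identity. Fix a smooth retraction $N$ of a neighborhood of $Q_7$ in $\bb C^8$ onto $Q_7$, and a compactly supported smooth function $\kappa$ on $Q_7$ equal to $1$ near $S^7$. If $\Psi$ is close to the identity, the Cauchy estimates make it $C^2$-close to the identity on the support of $\kappa$. Then
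\[\Theta_s(z)=N\big(z+s\kappa(z)(\Psi(z)-z)\big),\qquad0\le s\le1,\]
are diffeomorphisms of $Q_7$ which are $C^2$-close to the identity and equal to it outside a fixed compact set. Hence $\rho\circ\Theta_s^{-1}$ is strictly plurisubharmonic, and it is a potential for $\Theta_s\iota$. Finally, $\Theta_0\iota=\iota$ and $\Theta_1\iota=\Psi\iota$.
\end{proof}

The next lemma links the polynomial reentrance with the smooth one. It allows homotopies which are not holomorphic, by enlarging the base of the fibration as in Thurston's construction \cite{Th}.

\begin{lem}\label{lem homotopy}
If two smooth maps $\gamma_0,\gamma_1:Q_4\to G$ are homotopic, then $\Phi_{\gamma_0}\iota\sim\Phi_{\gamma_1}\iota$.
\end{lem}

\begin{proof}
Let $\gamma_t$ be a smooth homotopy and $e_t=\Phi_{\gamma_t}\iota$. Choose $r$ so that every $e_t(S^7)$ lies in the interior of $B_r$, and consider
\[\phi_t=\rho\circ\Phi_{\gamma_t}^{-1}+D\,\rho_4\circ\pi,\qquad D>0.\]
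Both summands are nonnegative. Both vanish on $e_t(S^7)$, because $\pi\Phi_{\gamma_t}=\pi$ and $\pi(S^7)=S^4$. So $d\phi_t=0$ at the points of $e_t(S^7)$.

The fibers of $\pi$ are complex submanifolds, and $\Phi_{\gamma_t}^{-1}$ is biholomorphic on each of them. Therefore the Levi form of the first summand is positive definite on $\ker d\pi$. The Levi form of $\rho_4\circ\pi$ is positive semidefinite, with kernel exactly $\ker d\pi$. By compactness, for $D$ large all the $\phi_t$ are strictly plurisubharmonic on $B_{r+1}$. Lemma \ref{lem cutoff} turns them into a path of potentials for $e_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $\gamma:Q_4\to G$ be the retraction onto $S^4$ followed by $\beta$. Then $\Phi_\gamma\iota=\iota\circ L$. Both $\theta$ and $\gamma$ represent the generator of $\pi_4(S^3)$, so Lemma \ref{lem homotopy} gives
\begin{equation}\label{eq class}
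\Phi\iota\sim\iota\circ L.
\end{equation}
If $\Phi$ belonged to $\Gamma$, we would have $\iota\sim\iota\circ L$. This is excluded by Lemma \ref{lem Moser} and Proposition \ref{prop Lagrangian}. Thus $\Phi\notin\Gamma$.

The open subgroup $\Gamma$ contains the connected group $SO_8(\bb C)$. Let $\delta\in O_8(\bb R)$ be a reflection. For $\Psi\in\Gamma$ we have
\[\delta\Psi\delta\iota=\delta\Psi\iota\delta\sim\delta\iota\delta=\iota,\]
so $\delta$ normalizes $\Gamma$. Hence $\Gamma\cup\Gamma\delta$ is an open subgroup containing $O_8(\bb C)$. The elements of $\Gamma\delta$ act by $-1$ on $H_7(Q_7)=\bb Z$, whereas $\Phi$ acts trivially by \eqref{eq class}. So $\Phi\notin\Gamma\cup\Gamma\delta$.
\end{proof}

\section{Exotic Involutions and Embeddings}

When a linear involution conjugates a reentrance to its inverse, their composition is again an involution. This is the source of the exotic smooth involutions in \cite{ADPR,DRS}, and it works for $\Phi$ as well. Let
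\[P=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\tau(A,B)=(PAP,PBP).\]
The involution $\tau$ preserves $Q_7$ and its $(-1)$-eigenspace has dimension four, so $\tau\in SO_8(\bb C)$.

\begin{theorem}\label{thm involution}
The polynomial automorphism $\tau\Phi$ is an involution of $Q_7$ which is not conjugate in $\Hol(Q_7)$ to a linear automorphism.
\end{theorem}

\begin{proof}
On the base, $\tau$ fixes $\lambda$ and takes $Z$ to $PZP$. Since $PC_\lambda P=\bar C_\lambda$ and $\theta^{-1}=\bar\theta=\lambda+\bar Z\bar C_\lambda Z$, we get
\[\theta(\lambda,PZP)=P\,\theta(\lambda,Z)^{-1}P.\]
Consequently
\begin{equation}\label{eq reverse}
\Phi\tau=\tau\Phi^{-1},
\end{equation}
and $(\tau\Phi)^2=\id$.

Suppose $\tau\Phi=\Psi g\Psi^{-1}$ with $\Psi\in\Hol(Q_7)$ and $g\in O_8(\bb C)$. As $\tau\Phi$ acts trivially on $H_7(Q_7)$, we have $\det g=1$. So $\tau\Phi$ lies in the connected group $\Psi SO_8(\bb C)\Psi^{-1}$, and hence in $\Gamma$. Since $\tau\in\Gamma$, this gives $\Phi\in\Gamma$, a contradiction.
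\end{proof}

We also see that $\Phi$ does not come from the ambient space.

\begin{cor}
$\Phi$ does not extend to a polynomial automorphism of $\bb C^8$. Equivalently, the inclusion $Q_7\subset\bb C^8$ and its composition with $\Phi$ are inequivalent closed embeddings.
\end{cor}

\begin{proof}
Let $q=\det A+\det B$, and suppose that $F$ is such an extension. It preserves the ideal generated by $q-1$, so $q\circ F-1=m(q-1)$ for a constant $m\neq0$. The origin is the only critical point of $q$. Hence $F(0)=0$, and so $m=1$. The automorphisms $F_s(z)=F(sz)/s$ then preserve $q$, and as $s\to0$ they converge to $dF_0\in O_8(\bb C)$. Their restrictions to $Q_7$ form a path from $\Phi$ to a linear map, which contradicts Theorem \ref{thm main}.
\end{proof}

Finally, the order of the exotic 8-sphere is visible in $\mathrm{Aut}(Q_7)$. By \eqref{eq reverse},
\[\Phi^2=(\Phi\tau\Phi^{-1})\,\tau,\]
and the two factors lie in the connected algebraic groups $\Phi SO_8(\bb C)\Phi^{-1}$ and $SO_8(\bb C)$. So $\Phi$ has order exactly two modulo the normal subgroup generated by the connected algebraic groups acting on $Q_7$.

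\begin{thebibliography}{ADPR07}

\bibitem[Abo12]{Ab}
M.~Abouzaid. Framed bordism and Lagrangian embeddings of exotic spheres. {\em Ann. of Math.}, 175:71--185, 2012.

\bibitem[ADPR07]{ADPR}
U.~Abresch, C.~Dur\'an, T.~P\"uttmann, and A.~Rigas. Wiedersehen metrics and exotic involutions of Euclidean spheres. {\em J. Reine Angew. Math.}, 605:1--21, 2007.

\bibitem[AF14]{AF}
A.~Asok and J.~Fasel. Algebraic vector bundles on spheres. {\em J. Topol.}, 7:894--926, 2014.

\bibitem[BFL14]{BFL}
C.~Bisi, J.-P.~Furter, and S.~Lamy. The tame automorphism group of an affine quadric threefold acting on a square complex. {\em J. \'Ec. polytech. Math.}, 1:161--223, 2014.

\bibitem[Bre67]{Br}
G.~Bredon. A $\pi_*$-module structure for $\Theta_*$ and applications to transformation groups. {\em Ann. of Math.}, 86:434--448, 1967.

\bibitem[DE15]{DE}
G.~Dimitroglou Rizell and J.~D.~Evans. Exotic spheres and the topology of symplectomorphism groups. {\em J. Topol.}, 8:586--602, 2015.

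\bibitem[DR09]{DR}
C.~Dur\'an and A.~Rigas. Equivariant homotopy and deformations of diffeomorphisms. {\em Differential Geom. Appl.}, 27:206--211, 2009.

\bibitem[DRS10]{DRS}
C.~Dur\'an, A.~Rigas, and L.~Speran\c ca. Bootstrapping Ad-equivariant maps, diffeomorphisms and involutions. {\em Mat. Contemp.}, 35:27--39, 2010.

\bibitem[EG91]{EG}
Y.~Eliashberg and M.~Gromov. Convex symplectic manifolds. {\em Proc. Sympos. Pure Math.}, 52(2):135--162, 1991.

\bibitem[Ess00]{Es}
A.~van den Essen. {\em Polynomial Automorphisms and the Jacobian Conjecture}. Birkh\"auser, 2000.

\bibitem[Fra68]{Fr}
D.~Frank. An invariant for almost-closed manifolds. {\em Bull. Amer. Math. Soc.}, 74:562--567, 1968.

\bibitem[Gal26]{GG}
F.~Galaz-Garc\'ia. Positive sectional curvature on exotic spheres in infinitely many dimensions. arXiv:2610.31528, 2026.

\bibitem[GD77]{GD}
M.~Gizatullin and V.~Danilov. Automorphisms of affine surfaces II. {\em Math. USSR Izv.}, 11:51--98, 1977.

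\bibitem[KM63]{KM}
M.~Kervaire and J.~Milnor. Groups of homotopy spheres I. {\em Ann. of Math.}, 77:504--537, 1963.

\bibitem[LLY26]{LLY}
K.~Liu, Z.~Liu, and S.-T.~Yau. Strongly positively curved homotopy spheres from quaternionic gluing. arXiv:2612.01142, 2026.

\bibitem[LV13]{LV}
S.~Lamy and S.~V\'en\'ereau. The tame and the wild automorphisms of an affine quadric threefold. {\em J. Math. Soc. Japan}, 65:299--320, 2013.

\bibitem[Sch72]{Sch}
R.~Schultz. Circle actions on homotopy spheres bounding plumbing manifolds. {\em Proc. Amer. Math. Soc.}, 36:297--300, 1972.

\bibitem[Spe16]{Sp}
L.~D.~Speran\c ca. Pulling back the Gromoll-Meyer construction and models of exotic spheres. {\em Proc. Amer. Math. Soc.}, 144:3181--3196, 2016.

\bibitem[SU04]{SU}
I.~Shestakov and U.~Umirbaev. The tame and the wild automorphisms of polynomial rings in three variables. {\em J. Amer. Math. Soc.}, 17:197--227, 2004.

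\bibitem[Thu76]{Th}
W.~Thurston. Some simple examples of symplectic manifolds. {\em Proc. Amer. Math. Soc.}, 55:467--468, 1976.

\bibitem[Tod62]{To}
H.~Toda. {\em Composition Methods in Homotopy Groups of Spheres}. Princeton University Press, 1962.

\bibitem[Woo68]{Wo1}
R.~Wood. Polynomial maps from spheres to spheres. {\em Invent. Math.}, 5:163--168, 1968.

\bibitem[Woo93]{Wo2}
R.~Wood. Polynomial maps of affine quadrics. {\em Bull. London Math. Soc.}, 25:491--497, 1993.

\end{thebibliography}
\end{document}
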